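\documentclass{amsart}

\usepackage[a4paper,hmargin=2.8cm,vmargin=3.5cm]{geometry}
\usepackage{amsfonts,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\ptl}{\partial}
\newcommand{\sph}{\mathbb{S}}
\newcommand{\Sg}{\Sigma}
\newcommand{\sg}{\sigma}
\newcommand{\Ga}{\Gamma}
\newcommand{\ind}{\mathcal{Q}}
\newcommand{\ele}{\mathcal{L}}
\newcommand{\escpr}[1]{\langle #1\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\begin{document}

\title[Isoperimetry in lens spaces]{Stable surfaces and the isoperimetric problem in lens spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}


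\begin{abstract}
We solve the isoperimetric problem in every lens space $L(p,q)$ with its round metric. The minimizers enclosing at most half of the volume are geodesic balls below an explicit threshold, which depends only on $p$, and tubes about shortest closed geodesics above it. This was known for $p\leq 3$ and for $p$ larger than an unspecified constant. We also prove that lens spaces have the least isoperimetric profile among spherical $3$-manifolds of the same volume, and that in any spherical $3$-manifold the isoperimetric spheres, tori and surfaces of higher genus can only occur in this order as the volume grows to one half.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

The \emph{isoperimetric problem} in a closed Riemannian manifold asks for the sets of least perimeter among those of a given volume. In the round sphere $\sph^3$ the solutions are the geodesic balls. The simplest quotients of $\sph^3$ are the \emph{lens spaces} $L(p,q)=\sph^3/\mathbb{Z}_p$. They contain a second family of candidates, the tubes about closed geodesics, whose boundaries are flat tori of revolution. The expected answer is that balls, tubes and their complements are the only minimizers.

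For the projective space $L(2,1)$ this was established in 1992 by Ritor\'e and Ros~\cite{ritore-ros}, who showed that stable constant mean curvature tori in $3$-dimensional space forms are flat. The difficulty for larger $p$ comes from surfaces of genus at least two. Viana~\cite{viana} excluded them for $p=3$ by means of the solution of the Willmore conjecture by Marques and Neves~\cite{marques-neves}. In the same paper he solved the problem for all $p\geq p_0$, where $p_0$ is produced by a compactness argument and is not explicit. As far as we know, the range $4\leq p<p_0$ has remained open, so that the answer was not available for any specified $p\geq 4$. Complete solutions in other spaces have been obtained by Viana~\cite{viana2} for real projective spaces of any dimension and, in recent preprints, for the cubic flat $3$-torus \cite{openai} and by Espinar and Mira~\cite{espinar-mira} for the Heisenberg space $\mathrm{Nil}_3$.

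Here we settle the problem for all $p$ and $q$. In Theorem~\ref{th:lens} we prove that
\begin{quotation}
``\emph{The isoperimetric regions of $L(p,q)$ with volume $v\leq\pi^2/p$ are the geodesic balls if $v<v_p$, the tubes about closed geodesics of length $2\pi/p$ if $v>v_p$, and both if $v=v_p$}''.
\end{quotation}
The threshold $v_p$ is the only volume at which the two candidates have equal perimeter. The theorem includes the uniqueness of minimizers, and its proof uses neither compactness in $p$ nor the Willmore conjecture.

Our treatment of genus zero uses a nodal argument employed by Rosales~\cite{rosales} for the partitioning problem in balls with radial weights, which has antecedents in Ros and Vergasta~\cite{ros-vergasta}. On a stable surface a Jacobi function has at most two nodal domains, whereas the topology may force more of them, and this makes minimizers of low genus rotationally symmetric. In genus zero we apply this principle to the normal component of a rotation. In genus one a version for subsolutions is applied to a function with the same nodal set as the Gaussian curvature, which is the idea of \cite{ritore-ros}. As in \cite{rosales}, the nodal argument gives nothing for higher genus. There we only have the bound $(1+H^2)\,A\leq 2\pi$ between the mean curvature $H$ and the area $A$, which comes from the method of Hersch~\cite{hersch} and Yang and Yau~\cite{yang-yau}. These three conclusions are known, see \cite{ritore-ros,ros,viana}, and we collect them with proofs in Theorem~\ref{th:stable}.

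The new step is Proposition~\ref{prop:main}, where higher genus is ruled out by looking at all volumes at once. Let $I$ be the isoperimetric profile and $T$ the perimeter of the tubes as a function of their volume. On an interval where balls and tubes fail to minimize, the Gauss--Bonnet formula makes $I^2-T^2$ strictly concave. At the left end of that interval this gives a lower bound for $HA$, and an elementary inequality for geodesic spheres shows that the bound is incompatible with $(1+H^2)\,A\leq 2\pi$. Differential inequalities for the profile go back to Bavard and Pansu~\cite{bavard-pansu}. Their combination with the genus and with area estimates is due to Hauswirth, P\'erez, Romon and Ros~\cite{hprr}, who obtained in this way partial results in flat manifolds, see also Milman~\cite{milman}. The method yields a complete answer in a lens space because the complement of a tube is again a tube. Thus $T$ shares the symmetry of $I$, and there is only one transition to control.

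The same proposition gives information on the other spherical $3$-manifolds. In Theorem~\ref{th:general} we show that
\begin{quotation}
``\emph{Among the quotients $\sph^3/\Ga$ by free actions of groups of order $p$, the lens spaces, and only they, have the least isoperimetric profile}''.
\end{quotation}
We also show that the minimizers in $\sph^3/\Ga$ are balls or tubes about shortest geodesics up to a certain volume, and have genus two or three from there up to half of the total volume. We do not determine that volume when $\Ga$ is not cyclic.

The rest of the paper has three sections. Section~\ref{sec:prelimi} compares balls with tubes and contains the nodal domain principle. Section~\ref{sec:stable} deals with stable surfaces. The isoperimetric results are proved in Section~\ref{sec:isop}.

\section{Preliminaries}
\label{sec:prelimi}

We fix here the notation and prove two auxiliary results, one numerical and one analytic.

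\subsection{Spherical space forms}
\label{subsec:forms}

Throughout the paper $\Ga\subset SO(4)$ is a finite group of order $p\geq 2$ acting freely on the unit sphere $\sph^3\subset\mathbb{C}^2$. We write $M:=\sph^3/\Ga$, and $V:=2\pi^2/p$ for its volume. When $\Ga$ is cyclic, $M$ is isometric to a \emph{lens space} $L(p,q)$, whose group is generated by
\[
(z_1,z_2)\longmapsto\big(e^{2\pi i/p}z_1,\,e^{2\pi iq/p}z_2\big),\qquad\gcd(p,q)=1.
\]

Let $s(\Ga)$ be the largest order of an element of $\Ga$. Thus $2\leq s(\Ga)\leq p$, and $s(\Ga)=p$ exactly for lens spaces. The stabilizer of a great circle acts freely on it and is therefore cyclic. Conversely, each cyclic subgroup preserves some great circle. Hence the shortest closed geodesics of $M$ have length $2\pi/s(\Ga)$. The two rotation angles of an element of order $m\geq 2$ are multiples of $2\pi/m$ which do not vanish modulo $2\pi$, so this element moves every point a distance at least $2\pi/m$. It follows that all balls of radius less than $\pi/s(\Ga)$ embed in $M$.

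By a \emph{solid torus} we mean the set $U\subset\sph^3$ of points at distance less than $r\in(0,\pi/2)$ from a great circle. It has volume $2\pi^2\sin^2r$ and boundary area $2\pi^2\sin 2r$, and its exterior is a solid torus about the polar circle. If any two $\Ga$-translates of $\overline{U}$ are equal or disjoint, we call the projection of $U$ a \emph{tube} about the corresponding closed geodesic of $M$. When the stabilizer of $U$ has order $s$, this geodesic has length $2\pi/s$, and a tube of volume $v$ has perimeter
\begin{equation}
\label{eq:tube}
T_s(v):=2\sqrt{v\,(V_s-v)},\qquad\text{where }V_s:=2\pi^2/s.
\end{equation}
Observe that $V_p=V$. In a lens space the solid tori about a $\Ga$-invariant great circle provide tubes of every volume $v\in(0,V)$, with perimeter $T_p(v)$.

\subsection{Comparison of balls and tubes}
\label{subsec:models}

Let $S(v)$ be the perimeter of a geodesic ball of volume $v\in[0,\pi^2]$ in $\sph^3$. In terms of the radius $r\in[0,\pi/2]$ we have
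\begin{equation}
\label{eq:ball}
v=\pi\,(2r-\sin 2r),\qquad S=4\pi\sin^2r,\qquad S'(v)=2\cot r.
\end{equation}
So $S$ is increasing and concave, and for $v>0$ it satisfies
\begin{equation}
\label{eq:4pi}
\big(1+S'(v)^2/4\big)\,S(v)=4\pi.
\end{equation}
For an integer $s\geq 2$ we define $J_s:=\min\{S,T_s\}$ on $[0,V_s]$.

\begin{lemma}
\label{lem:models}
For every integer $s\geq 2$ there is $v_s\in(0,V_s/2)$ such that $S<T_s$ on $(0,v_s)$ and $S>T_s$ on $(v_s,V_s]$. The ball of volume $v_s$ has radius less than $\pi/s$. Moreover,
\begin{equation}
\label{eq:key}
S(v)^2+(V_s-2v)^2>2\pi\,S(v)\qquad\text{for all }v\in(0,v_s].
\end{equation}
\end{lemma}

\begin{proof}
Let $\psi(v):=v+S(v)^2/(4v)$, so that $S^2-T_s^2=4v\,(\psi-V_s)$. We need three properties of this function.

(a) \emph{$\psi$ is strictly increasing on $(0,\pi^2]$ and $\psi(0^+)=0$.} The limit is clear from \eqref{eq:ball}. With $\tau:=S/(2v)$ we have
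\[
\psi'=1+2\tau\cot r-\tau^2=\big(\cot(r/2)-\tau\big)\big(\tan(r/2)+\tau\big).
\]
So it is enough to check that $S\tan(r/2)<2v$. Both sides vanish at $r=0$, and
\[
\frac{d}{dr}\big(S\tan(r/2)\big)=\frac{1+2\cos r}{1+\cos r}\,S<2S=\frac{d}{dr}(2v).
\]

(b) \emph{$\psi(v)>2v$ on $(0,\pi^2/2]$.} This is equivalent to $S(v)>2v$. For $r=3\pi/8$ we have $2v=\pi\,(3\pi/2-\sqrt2)>\pi^2$ and $S=\pi\,(2+\sqrt2)>2v$. The claim follows because $S(v)/v$ is decreasing.

(c) \emph{$\psi^2>2\pi S$ on $(0,\pi^2]$.} Put $t:=\sin r$ and $x:=v/(\pi t)$. Then $\psi=\pi t\,(x+4t^2/x)$ and $2\pi S=8\pi^2t^2$. Hence the claim reads $x+4t^2/x>2\sqrt2$, that is,
\begin{equation}
\label{eq:x}
(\sqrt2-x)^2>2\,(1-2t^2).
\end{equation}
This is obvious for $t^2>1/2$. Suppose $t^2\leq 1/2$. As $(1-y)^{-1/2}\leq 1+y$ for $0\leq y\leq 1/2$, we get
\[
x=\frac4t\int_0^t\frac{\xi^2\,d\xi}{\sqrt{1-\xi^2}}\leq\frac43\,t^2+\frac45\,t^4<\sqrt2\,\Big(t^2+\frac{t^4}{2}\Big)\leq\sqrt2\,\big(1-\sqrt{1-2t^2}\,\big).
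\]
The strict inequality holds since $\sqrt2-4/3>0.08$ and $4/5-\sqrt2/2<0.1$. This proves \eqref{eq:x}.

Since $V_s\leq\pi^2$, property (b) gives $\psi(V_s/2)>V_s$. By (a) there is a unique $v_s$ with $\psi(v_s)=V_s$, it lies in $(0,V_s/2)$, and $S-T_s$ has the stated signs. For $v\leq v_s$ we have $V_s-2v\geq\psi(v)-2v>0$. Therefore
\[
S^2+(V_s-2v)^2\geq S^2+\Big(\frac{S^2}{4v}-v\Big)^2=\psi^2>2\pi S,
\]
which is \eqref{eq:key}.

Finally, let $r_s$ be the radius corresponding to $v_s$. Clearly $r_s<\pi/2$. For $s\geq 3$, property (c) at $v_s$ yields $\sin r_s<\pi/(\sqrt2\,s)$. This is less than $\sin(\pi/s)$, because $(\sin y)/y\geq 3\sqrt3/(2\pi)>1/\sqrt2$ on $(0,\pi/3]$.
\end{proof}

\subsection{Nodal domains}
\label{subsec:nodal}

Let $\Sg$ be a closed connected Riemannian surface and $\rho\in C^\infty(\Sg)$. Consider the operator $\ele:=\Delta+\rho$ and its quadratic form
\begin{equation}
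\label{eq:index}
\ind(f):=\int_\Sg\big(|\nabla f|^2-\rho f^2\big)\,da,\qquad f\in H^1(\Sg).
\end{equation}
The \emph{nodal domains} of a smooth function $w$ are the components of $\{w\neq 0\}$. Part (i) below is the Courant-type theorem in \cite[Prop.~2.1]{rosales} for empty boundary, and part (ii) is its analogue for subsolutions.

\begin{proposition}
\label{prop:courant}
Assume that $\ind(f)\geq 0$ whenever $\int_\Sg f\,da=0$, and let $w\in C^\infty(\Sg)$.
\begin{itemize}
\item[(i)] If $\ele w=0$, then $w$ has at most two nodal domains.
\item[(ii)] If $w\,\ele w>0$ at every point where $w\neq 0$, then $w$ has at most one nodal domain.
\end{itemize}
\end{proposition}

\begin{proof}
Take two different nodal domains $D_1,D_2$, and let $w_i$ equal $w$ on $D_i$ and $0$ elsewhere. Then $w_i\in H^1(\Sg)$, and integration by parts gives $\ind(w_i)=-\int_{D_i}w\,\ele w\,da$. Choose $\alpha\neq 0$ so that $f:=w_1+\alpha w_2$ has mean zero. We obtain
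\[
0\leq\ind(f)=\ind(w_1)+\alpha^2\,\ind(w_2).
\]
In case (ii) the right-hand side is negative, a contradiction. In case (i) it vanishes, so $f$ minimizes $\ind$ among mean zero functions. Hence $f$ is smooth and $\ele f$ is constant. If there were a third nodal domain, $f$ would vanish on it. Then $\ele f=0$, and unique continuation \cite{aronszajn} would give $f\equiv 0$, which is false.
\end{proof}

\section{Stable surfaces}
\label{sec:stable}

In this section we describe stable surfaces according to their genus, and compute the area of those of genus at most one.

\subsection{Stability and genus}
\label{subsec:genus}

Let $\Sg\subset M$ be a closed embedded surface with unit normal $N$. It is orientable because $M$ is. We denote its area by $A$, the eigenvalues of $\nabla N$ by $k_1,k_2$, its mean curvature by $H:=(k_1+k_2)/2$, and its Gaussian curvature by $K=1+k_1k_2$. From now on $\ele$ and $\ind$ are the \emph{Jacobi operator} and the \emph{index form} of $\Sg$, which correspond to the potential
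\begin{equation}
\label{eq:potential}
\rho:=2+k_1^2+k_2^2=4\,(1+H^2)-2K.
\end{equation}
We say that $\Sg$ is \emph{stable} if $H$ is constant and $\ind(f)\geq 0$ for every $f$ with mean zero. These are the first and second order conditions for minimizing area under a volume constraint \cite{bce}.

Since $\rho>0$, testing with locally constant functions shows that a stable surface is connected. If it has genus $g$, the Gauss--Bonnet formula gives
\begin{equation}
\label{eq:gb}
\int_\Sg\rho\,da=4\,(1+H^2)\,A+8\pi\,(g-1).
\end{equation}

In the next result, (i) is also a consequence of Hopf's theorem on constant mean curvature spheres, (ii) is due to Ritor\'e and Ros~\cite{ritore-ros}, and for (iii) see \cite{ros,viana}.

\begin{theorem}
\label{th:stable}
Let $\Sg\subset M$ be a stable surface of genus $g$, and let $\widetilde\Sg$ be its preimage in $\sph^3$.
\begin{itemize}
\item[(i)] If $g=0$, then every component of $\widetilde\Sg$ is a round sphere.
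\item[(ii)] If $g=1$, then every component of $\widetilde\Sg$ is the boundary of a solid torus.
\item[(iii)] If $g\geq 2$, then $g\leq 3$ and
\begin{equation}
\label{eq:2pi}
(1+H^2)\,A\leq 2\pi.
\end{equation}
\end{itemize}
\end{theorem}

\begin{proof}
(i). As $\Sg$ is simply connected, we may identify it isometrically with any component of $\widetilde\Sg$. Fix $x\in\Sg$. Let $X$ be a Killing field of $\sph^3$ generating the rotations about the great circle through $x$ with direction $N(x)$. These rotations preserve the mean curvature, so $w:=\escpr{X,N}$ satisfies $\ele w=0$. At $x$ we have $X=0$ and $\nabla_NX=0$. Thus $w(x)=0$, and for $e\in T_x\Sg$,
\[
e(w)=\escpr{\nabla_eX,N}=-\escpr{\nabla_NX,e}=0.
\]

Suppose $w\not\equiv 0$. By Cheng~\cite[Thm.~2.5]{cheng}, the component of $w^{-1}(0)$ through $x$ is a finite graph whose vertices, the critical zeros of $w$, have degree at least four. If it has $n_0\geq 1$ vertices and $n_1\geq 2n_0$ edges, then it divides the sphere $\Sg$ into $2-n_0+n_1\geq 3$ regions. Each of them contains a nodal domain, which contradicts Proposition~\ref{prop:courant} (i). Hence $w\equiv 0$. So $\Sg$ is invariant under the rotations about its normal geodesic at $x$, and $x$ is an umbilical point. Since $x$ is arbitrary, $\Sg$ is a round sphere.

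(ii). The Hopf differential of $\Sg$ is holomorphic and vanishes exactly at the umbilical points. A torus in $M$ is not totally umbilical, and a non-trivial holomorphic quadratic differential on a torus has no zeros. Hence $k_1\neq k_2$ everywhere, and the induced metric multiplied by $|k_1-k_2|$ is flat. This means that $\Delta\log|k_1-k_2|=2K$.

Put $b:=1+H^2$ and define $w\in C^\infty(\Sg)$ by $|k_1-k_2|=2\sqrt{b}\,e^w$. Then
\[
K=b\,(1-e^{2w}),\qquad\rho=2b\,(1+e^{2w}),\qquad\Delta w=2b\,(1-e^{2w}),
\]
and therefore
\[
\ele w=4b\,e^w\,(w\cosh w-\sinh w).
\]
So $w\,\ele w>0$ wherever $w\neq 0$. By Proposition~\ref{prop:courant} (ii) the function $w$ does not change sign, and neither does $K$. Since $\int_\Sg K\,da=0$, we get $w\equiv 0$. Thus the principal curvatures are constant and distinct. It is classical that a closed connected surface of $\sph^3$ with this property is congruent to $\sph^1(\cos r)\times\sph^1(\sin r)$ for some $r$.

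(iii). There is a non-constant holomorphic map $\phi:\Sg\to\sph^2\subset\mathbb{R}^3$ of degree $d\leq\lfloor(g+3)/2\rfloor$, see \cite[p.~261]{gh}. By Hersch's lemma \cite{hersch,yang-yau}, after composing with a M\"obius transformation we may assume that its three coordinates have mean zero. Stability and \eqref{eq:gb} give
\[
0\leq\sum_{i=1}^3\ind(\phi_i)=8\pi d-4\,(1+H^2)\,A-8\pi\,(g-1).
\]
For $g\geq 4$ we have $d\leq g-1$, which is impossible. For $g=2,3$ we have $d\leq g$, and \eqref{eq:2pi} follows.
\end{proof}

\subsection{Regions bounded by stable spheres and tori}
\label{subsec:areas}

The surface $\widetilde\Sg$ may have several components, and the next lemma takes this into account.

\begin{lemma}
\label{lem:areas}
Let $s$ be an integer with $s(\Ga)\leq s\leq p$. Let $E\subset M$ be a smooth open set of volume $v\leq V/2$ whose boundary $\Sg$ is stable, with genus $g$ and area $A$.
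\begin{itemize}
\item[(i)] If $g=0$, then $A\geq S(v)$. If equality holds and $v<V/2$, then $E$ is a geodesic ball.
\item[(ii)] If $g=1$, then $A\geq T_s(v)$. If equality holds, and either $v<V/2$ or $s=p$, then $s=s(\Ga)$ and $E$ is a tube about a closed geodesic of length $2\pi/s$.
\end{itemize}
\end{lemma}

\begin{proof}
Since $\Sg$ is connected, the components of $M\setminus\Sg$ are $E$ and $E':=M\setminus\overline{E}$. By Theorem~\ref{th:stable}, each component of $\widetilde\Sg$ divides $\sph^3$ into two balls if $g=0$, and into two solid tori if $g=1$. Among these finitely many sets choose one, $U$, of least volume. It contains no component of $\widetilde\Sg$, for one side of such a component would be a smaller set of the family. So $U$ is a component of $\sph^3\setminus\widetilde\Sg$, and it covers $E$ or $E'$. Each component of $\widetilde\Sg$ has the preimage of $E$ on one side and that of $E'$ on the other. Hence different translates of $U$ have disjoint closures.

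Let $u\in\{v,V-v\}$ be the volume of the projection of $U$, and let $m$ be the order of the stabilizer of $U$. If $g=0$, the stabilizer fixes the center of $U$, so $m=1$ and $A=S(u)$. As $v\leq u\leq\pi^2$ and $S$ is strictly increasing, (i) follows.

If $g=1$, the stabilizer preserves the core circle of $U$, so $m\leq s(\Ga)\leq s$. By \eqref{eq:tube} we have $A=T_m(u)\geq T_s(u)$, with equality only for $m=s$. Moreover,
\[
T_s(V-v)^2-T_s(v)^2=4\,(V-2v)\,(V_s-V)\geq 0.
\]
This gives $A\geq T_s(v)$. Suppose that equality holds, so that $m=s=s(\Ga)$. If $s=p$, then $U$ and its exterior are $\Ga$-invariant solid tori, and both $E$ and $E'$ are tubes of the required kind. If $s<p$ and $v<V/2$, the last inequality is strict, so $U$ covers $E$.
\end{proof}

\section{The isoperimetric problem}
\label{sec:isop}

We now combine the previous results with the behavior of the least perimeter as a function of the volume.

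The \emph{isoperimetric profile} $I(v)$ of $M$ is the infimum of the perimeters of the measurable sets of volume $v\in[0,V]$. A set attaining it is an \emph{isoperimetric region}, or a \emph{minimizer}. Sets are identified when they differ by a null set. We use the following standard facts, see \cite{morgan,ros,ritore-book}. The function $I$ is continuous on $[0,V]$, with $I(0)=0$ and $I(V-v)=I(v)$. Minimizers exist for every $v\in(0,V)$, and each of them is an open set with smooth embedded stable boundary. By the genus, area and mean curvature of a minimizer we mean those of its boundary, oriented by the outer normal.

The first lemma is the usual computation with parallel surfaces, as in \cite{bavard-pansu,hprr}.

\begin{lemma}
\label{lem:support}
Let $E$ be a minimizer of volume $v$, genus $g$, area $A$ and mean curvature $H$. There is a smooth function $P\geq I$ defined near $v$ such that $P(v)=I(v)=A$ and $P'(v)=2H$. For $2\leq s\leq p$, the function $F:=P^2-T_s^2$ satisfies
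\begin{equation}
\label{eq:F}
F'(v)=4HA-4\,(V_s-2v),\qquad F''(v)=-\frac{16\pi\,(g-1)}{A}.
\end{equation}
\end{lemma}

\begin{proof}
Move $\Sg=\ptl E$ a signed distance $t$ along the outer normal. The area $a(t)$ and the enclosed volume $u(t)$ satisfy
\[
u'(t)=a(t),\qquad a'(0)=2HA,\qquad a''(0)=4H^2A-\int_\Sg\rho\,da.
\]
Define $P$ by $P(u(t))=a(t)$. Then $P\geq I$, $P'(v)=2H$ and $P''(v)=-A^{-2}\int_\Sg\rho\,da$. From \eqref{eq:gb} we deduce
\[
(P^2)''(v)=8H^2-\frac2A\int_\Sg\rho\,da=-8-\frac{16\pi\,(g-1)}{A}.
\]
It remains to note that $(T_s^2)'(v)=4\,(V_s-2v)$ and $(T_s^2)''=-8$.
\end{proof}

The next proposition is the core of the paper. Only its alternative (A) is needed for lens spaces.

\begin{proposition}
\label{prop:main}
Let $s$ be an integer with $s(\Ga)\leq s\leq p$, and let $c\in(0,V/2]$. Assume that
\[
\text{\emph{(A)} }\ s=p\text{ and }c=V/2,\qquad\text{or}\qquad\text{\emph{(B)} }\ I(c)\geq J_s(c).
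\]
Then $I\geq J_s$ on $[0,c]$. Moreover, a minimizer of volume $v\in(0,c)$ and area $J_s(v)$ has genus at most one. Under \emph{(A)} this is also true for $v=c$.
\end{proposition}

\begin{proof}
Put $D:=I^2-T_s^2$. For a minimizer of volume $v$, the function $F$ in Lemma~\ref{lem:support} satisfies $F\geq D$ near $v$ and $F(v)=D(v)$.

Suppose that the open set $\{v\in(0,c)\,;\,I(v)<J_s(v)\}$ is not empty, and let $(a,b)$ be one of its components. Then $I(a)=J_s(a)$, and $D<0$ on $(a,b)$. At the other end we have $I(b)=J_s(b)$, unless (A) holds, $b=V/2$ and $I(b)<J_s(b)$.

By Lemma~\ref{lem:areas}, every minimizer with volume $v\in(a,b)$ has genus at least two. So it satisfies \eqref{eq:2pi}, and $F''(v)<0$ by \eqref{eq:F}. Hence the difference between $D$ and an affine function never has a local minimum in $(a,b)$. This shows that $D$ is strictly concave on $[a,b]$. Writing $D'_\pm$ for its one-sided derivatives, we also have
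\begin{equation}
\label{eq:slope}
4HA-4\,(V_s-2v)=F'(v)\geq D'_+(v)
\end{equation}
for any minimizer of volume $v\in(a,b)$. We distinguish two cases.

\emph{Case 1: $b\leq v_s$.} Since $v_s<V_s/2$, the exceptional situation at $b$ does not occur. Thus $I<S$ on $(a,b)$ and $I(b)=S(b)$. Together with the concavity of $D$, this implies
\[
D'_+(v)\geq D'_-(b)\geq(S^2-T_s^2)'(b)=2S(b)\,S'(b)-4\,(V_s-2b),\qquad v\in(a,b).
\]
Take minimizers with volumes $v\uparrow b$. Their areas tend to $S(b)$, and \eqref{eq:slope} gives $\liminf 2H\geq S'(b)>0$. By \eqref{eq:4pi} we obtain $\liminf\,(1+H^2)\,A\geq 4\pi$, which contradicts \eqref{eq:2pi}.

\emph{Case 2: $b>v_s$.} We claim that there is $b'\geq b$ such that $D$ is strictly concave on $[a,b']$ and $D(b')\geq D(a)$.

If $I(b)=J_s(b)$, then $D(b)=0\geq D(a)$ and we take $b'=b$. Otherwise $s=p$, $b=V/2$ and $I(b)<J_s(b)$. By Lemma~\ref{lem:areas} and by passing to complements, all minimizers with volume in $(a,V-a)$ then have genus at least two. As before, $D$ is strictly concave on $[a,V-a]$. Both $I$ and $T_p$ are symmetric about $V/2$, so $D(V-a)=D(a)$ and we take $b'=V-a$. This proves the claim.

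It follows that $D$ attains its maximum over $[a,b']$ at an interior point, and is strictly increasing to the left of that point. As $D<0$ on $(a,b)$, we get $D(a)<0$, that is, $J_s(a)<T_s(a)$. By Lemma~\ref{lem:models},
\[
0<a<v_s\qquad\text{and}\qquad I(a)=S(a).
\]
For $v>a$ close to $a$ we have $D'_+(v)\geq 0$, and \eqref{eq:slope} yields $HA\geq V_s-2v>0$. Multiplying \eqref{eq:2pi} by $A$, we find
\begin{equation}
\label{eq:contra}
2\pi A\geq A^2+(HA)^2\geq A^2+(V_s-2v)^2.
\end{equation}
Letting $v\downarrow a$ we arrive at $2\pi S(a)\geq S(a)^2+(V_s-2a)^2$, which contradicts \eqref{eq:key}.

We have proved that $I\geq J_s$ on $[0,c]$. Under (A) this inequality persists in a neighborhood of $V/2$, since there $J_p=T_p$ and both sides are symmetric.

Now consider a minimizer as in the statement, with volume $v$ and area $A=J_s(v)$, and suppose that its genus is at least two. Near $v$ we have $P\geq I\geq J_s$, with equality at $v$.
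\begin{itemize}
\item If $v<v_s$, then $2H=P'(v)=S'(v)$. So $(1+H^2)\,A=4\pi$ by \eqref{eq:4pi}, against \eqref{eq:2pi}.
\item If $v>v_s$, then $F$ has a local minimum at $v$, against $F''(v)<0$.
\item If $v=v_s$, then $F(v)=0$ and $F\geq 0$ to the right of $v$. Hence $F'(v)\geq 0$, and \eqref{eq:contra} holds with $A=S(v_s)$, against \eqref{eq:key}.
\end{itemize}
So the genus is at most one.
\end{proof}

We can now solve the isoperimetric problem in lens spaces. Recall that $v_p=\pi\,(2r_p-\sin 2r_p)$, where $r_p$ is the unique root in $(0,\pi/2)$ of
\begin{equation}
\label{eq:rp}
2r-\sin 2r+\frac{4\sin^4r}{2r-\sin 2r}=\frac{2\pi}{p}.
\end{equation}

\begin{theorem}
\label{th:lens}
Let $p\geq 2$ and $q$ be coprime integers. The isoperimetric profile of $L(p,q)$ is
\[
I(v)=\min\Big\{S(v),\ 2\sqrt{v\,(2\pi^2/p-v)}\Big\},\qquad 0\leq v\leq\pi^2/p.
\]
The isoperimetric regions of volume $v\in(0,\pi^2/p]$ are exactly:
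\begin{itemize}
\item[(i)] the geodesic balls, if $v<v_p$,
\item[(ii)] the tubes about closed geodesics of length $2\pi/p$, if $v>v_p$,
\item[(iii)] the sets of both kinds, if $v=v_p$.
\end{itemize}
The isoperimetric regions of larger volume are the complements of these sets.
\end{theorem}

\begin{proof}
Proposition~\ref{prop:main} (A) gives $I\geq J_p$ on $[0,V/2]$. For $v\leq v_p$ a ball of volume $v$ has radius less than $\pi/p$ by Lemma~\ref{lem:models}. So it embeds in $L(p,q)$ with any center, and its perimeter is $S(v)=J_p(v)$. For $v\geq v_p$, tubes of volume $v$ about closed geodesics of length $2\pi/p$ exist and have perimeter $T_p(v)=J_p(v)$. Hence $I=J_p$, and all the listed sets are minimizers.

Conversely, a minimizer of volume $v\leq V/2$ has area $J_p(v)$, so its genus is at most one by Proposition~\ref{prop:main}. If the genus is zero, Lemma~\ref{lem:areas} gives $J_p(v)\geq S(v)$. Then $v\leq v_p<V/2$, equality holds, and the minimizer is a ball. If the genus is one, the same lemma gives $J_p(v)\geq T_p(v)$. Then $v\geq v_p$ and the minimizer is a tube about a closed geodesic of length $2\pi/p$.
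\end{proof}

\begin{remarks}
(i). The profile does not depend on $q$. For example, $L(5,1)$ and $L(5,2)$ have the same profile, although they are not homotopy equivalent.

(ii). Equation~\eqref{eq:rp} gives $r_p\sim 2\pi/(3p)$ and $v_p\sim 32\pi^4/(81p^3)$ as $p\to\infty$. The ratio between the two sides of \eqref{eq:key} at $v=v_p$, with $s=p$, tends to $9/8$. This margin is what makes the argument uniform in $p$.

(iii). Proposition~\ref{prop:main} uses global minimality. It does not exclude stable surfaces of genus two or three which are not isoperimetric.
\end{remarks}

Our last result concerns groups which need not be cyclic.

\begin{theorem}
\label{th:general}
Let $M=\sph^3/\Ga$, where $\Ga$ has order $p\geq 2$ and acts freely, and put $s:=s(\Ga)$.
\begin{itemize}
\item[(i)] We have $I\geq J_p$ on $[0,V/2]$, with equality on $[0,v_p]$. If equality holds at some volume in $(v_p,V/2]$, then $M$ is a lens space.
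\item[(ii)] There is $v_*\in[v_p,V/2]$ such that $I=J_s$ on $[0,v_*]$, every minimizer of volume $v<v_*$ is a geodesic ball $($with $v\leq v_s)$ or a tube about a shortest closed geodesic $($with $v\geq v_s)$, and every minimizer with volume in $(v_*,V/2]$ has genus two or three.
\end{itemize}
\end{theorem}

\begin{proof}
(i). The inequality is Proposition~\ref{prop:main} (A). It is an equality for $v\leq v_p$ because balls of radius less than $\pi/p$ embed in $M$. If $I(v)=J_p(v)$ for some $v\in(v_p,V/2]$, then a minimizer of volume $v$ has genus at most one and area $T_p(v)<S(v)$. By Lemma~\ref{lem:areas} its genus is one and $s(\Ga)=p$.

(ii). We first check that $I\leq J_s$ on $[0,V/2]$. For $v\leq v_s$ this follows from Lemma~\ref{lem:models}, by using embedded balls. To see that $I\leq T_s$ we adapt the argument given for balls by Morgan and Johnson~\cite{morgan-johnson}. Let $\gamma$ be a shortest closed geodesic, and let $u(r)$ be the volume of its $r$-neighborhood, for $0<r<\pi/2$. Denote by $\theta(r)\in[0,1]$ the proportion of unit normal vectors to $\gamma$ whose geodesics minimize the distance to $\gamma$ up to time $r$. This function is non-increasing, so
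\[
u(r)=\int_0^r\theta(t)\,V_s\sin 2t\,dt\geq\theta(r)\,V_s\sin^2r.
\]
By the coarea formula the neighborhood has perimeter $u'(r)$ for almost every $r$. The function $T_s$ is concave, vanishes at $0$ and increases on $[0,V/2]$. Hence, for almost every $r$ with $u(r)\leq V/2$,
\[
I(u(r))\leq\theta(r)\,T_s(V_s\sin^2r)\leq T_s\big(\theta(r)\,V_s\sin^2r\big)\leq T_s(u(r)).
\]
By continuity, $I\leq T_s$ on $[0,V/2]$.

Let $v_*$ be the supremum of the volumes $c\leq V/2$ for which some minimizer has genus at most one. By the proof of (i) we have $v_*\geq v_p$. The assertion about $(v_*,V/2]$ follows from Theorem~\ref{th:stable} (iii). Given $v<v_*$, choose one such volume $c>v$. Lemma~\ref{lem:areas} gives $I(c)\geq J_s(c)$, so Proposition~\ref{prop:main} (B) applies. We deduce that $I(v)=J_s(v)$ and that all minimizers of volume $v$ have genus at most one. They are identified by the equality cases of Lemma~\ref{lem:areas}. Finally, $I(v_*)=J_s(v_*)$ by continuity.
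\end{proof}

\begin{remarks}
(i). Lifting Theorem~\ref{th:general} (i) at $v=V/2$ gives a sharp inequality in the sphere. If a set $E\subset\sph^3$ of volume $\pi^2$ is invariant under a non-trivial finite group of isometries acting freely, then its perimeter is at least $2\pi^2$. Equality holds only when $E$ is bounded by a minimal Clifford torus. For the antipodal group this is contained in \cite{ritore-ros}.

(ii). Since $J_p(v)\geq 2v$ on $[0,V/2]$, with equality for $v>0$ only at $V/2$, the Cheeger constant of any non-simply connected spherical $3$-manifold is at least $2$. It equals $2$ precisely for the lens spaces.
\end{remarks}

\end{document}
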